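\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\E}{\mathbf{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Counting Hypergraph Colourings up to the Hardness Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We obtain a deterministic approximation scheme (FPTAS) and an almost uniform sampler for the
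  proper $q$-colourings of $k$-uniform hypergraphs of maximum degree $\Delta$, whenever $k,q\ge3$
  and $\Delta\le q^{k/2}/60$. For odd $k$ the range extends to $\Delta\le q^{(k+1)/2}/(2500k)$.
  Conversely, approximate counting is NP-hard if $\Delta\ge Cq^{\lceil k/2\rceil}$, where $C$ is an
  absolute constant. The threshold is therefore $q=\Theta(\Delta^{1/\lceil k/2\rceil})$ for every
  $k\ge3$. The best exponent known before was $2/(k-1)$. For linear hypergraphs our algorithms need
  only $q\ge14\Delta^{1/(k-1)}$, which is the order required by the local lemma itself.
\end{abstract}

\maketitle

\section{Introduction}

A colouring of a hypergraph is \emph{proper} if no edge is monochromatic. By the local lemma of
Erd\H{o}s and Lov\'asz \cite{EL75}, a $k$-uniform hypergraph of maximum degree $\Delta$ has a proper
$q$-colouring once $q\ge(\ee k\Delta)^{1/(k-1)}$, and the algorithm of Moser and Tardos \cite{MT10}
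finds one. Counting and sampling these colourings is more delicate. When $q\ll\Delta$, recolouring
one vertex at a time need not connect the proper colourings \cite{FM11}, so the usual Markov chain
is not available.

Building on a method of Moitra \cite{Moi19}, Guo, Liao, Lu and Zhang \cite{GLLZ19} gave a
\emph{fully polynomial-time approximation scheme} (FPTAS) for $k\ge28$ and
$q>357\Delta^{14/(k-14)}$. They asked for the optimal exponent of $\Delta$. The exponent was lowered
to roughly $9/k$ in \cite{FHY21}, to roughly $3/k$ in \cite{JPV21,HSW21}, and to roughly
$(2+o_q(1))/k$ by Wang and Yin \cite{WY24}. The best bound so far is due to Liu, Wang, Yin, Zhang
and Zhou \cite{LWYZZ26}; see \cite{Ach26,JMP26} for asymmetric versions. They handle all constraint
satisfaction problems with violation probability $p$ and dependency degree $D$ such that
$4\ee p(D+1)^2\le1$. For colourings, $p=q^{1-k}$ and $D+1\le k\Delta$, which gives
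\begin{equation}\label{eq:previous}
  \Delta\le\frac{q^{(k-1)/2}}{2\sqrt{\ee}\,k}.
\end{equation}

Their condition is tight for general constraints, but \eqref{eq:previous} does not meet the known
lower bound for colourings. Galanis, Guo and Wang \cite{GGW23} proved NP-hardness for even $q\ge4$,
even $k\ge4$ and $\Delta\ge5q^{k/2}$. They conjectured that there is an efficient algorithm up to
$\Delta$ of order $q^{k/2}$, and they left hardness for odd $q$ and for odd $k$ open.

We prove this conjecture for $k,q\ge3$, and we show that for odd $k$ one can go further. Throughout,
$k$, $q$ and $\Delta$ are constants, and the exponents of the running times depend on them. By a
\emph{sampler} we mean an algorithm whose output is within total variation distance $\eps$ of a
uniformly random proper colouring. Its running time must be polynomial in $1/\eps$ and in the number
$n$ of vertices.

\begin{theorem}\label{thm:main}
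  Let $k,q\ge3$. Suppose that
  \[
    \Delta\le\frac{q^{k/2}}{60},\qquad\text{or that $k$ is odd and}\quad
    \Delta\le\frac{q^{(k+1)/2}}{2500k}.
  \]
  Then there are an FPTAS and a sampler for the proper $q$-colourings of $k$-uniform hypergraphs of
  maximum degree at most $\Delta$. In particular, it suffices that
  $q\ge87\Delta^{1/\lceil k/2\rceil}$.
\end{theorem}

Compared with \eqref{eq:previous}, the degree grows by a factor of order $k\sqrt q$ for all $k$, and
by a factor of order $q$ for odd $k$. The exponent $2/(k-1)$ becomes $2/k$ or $2/(k+1)$, according
to the parity of $k$.

A hypergraph has \emph{overlap at most $b$} if any two edges share at most $b$ vertices, and it is
\emph{linear} if $b=1$. For linear hypergraphs, Frieze and Anastos \cite{FA17} reached the exponent
$1/(k-1)$ under the extra assumption $q=\Omega(\log n)$. Without that assumption the known exponent
was again about $2/k$ \cite{FGW22,LWYZZ26}.

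\begin{theorem}\label{thm:overlap}
  Let $k,q\ge3$ and $1\le b\le k/2$. The conclusion of Theorem~\ref{thm:main} holds for hypergraphs
  of overlap at most $b$ if
  \[
    \Delta\le\frac{q^{k-b}}{30k\,2^{k-2b}}.
  \]
  In particular, it holds for linear hypergraphs if $q\ge14\Delta^{1/(k-1)}$.
\end{theorem}

For linear hypergraphs and $k\ge4$, approximate counting is hard at degree $O(kq^{k-1}\log q)$
\cite{GGW23}, so the exponent $1/(k-1)$ is optimal. Our last result shows that the other exponents
above are optimal too, whatever the parities of $q$ and $k$. An FPRAS is the randomized counterpart
of an FPTAS.

\begin{theorem}\label{thm:hard}
  There is an absolute constant $C$ such that the following holds unless $\mathrm{NP}=\mathrm{RP}$.
  If $k\ge3$, $q\ge2$ and $\Delta\ge Cq^{\lceil k/2\rceil}$, then there is no FPRAS for the number
  of proper $q$-colourings of $k$-uniform hypergraphs of maximum degree at most $\Delta$. If
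  $2\le b\le k/2$, $q\ge C$ and $\Delta\ge Cq^{k-b}$, then there is none even for overlap at most
  $b$.
\end{theorem}

Thus the critical number of colours is $\Delta^{1/\lceil k/2\rceil}$ up to an absolute constant
factor. For even $k$ and $q\ge3$ the critical degree is also determined up to an absolute constant
factor. For odd $k$ a factor $O(\min\{k,\sqrt q\})$ in the degree remains.

We now outline the algorithm. Following \cite{WY24}, we insert the edges one at a time. To measure
the effect of a new edge $S$, we take two independent colourings $X$ and $Y$ and grow a set
$U\supseteq S$ on which they can be exchanged. Such exchanges go back to disagreement percolation
\cite{vdB93}, and the coupling of \cite{WY24} is also driven by two independent samples. The obvious
rule is to absorb an edge when, for some colour $c$, each of its vertices has colour $c$ in $X$ or
in $Y$. This costs a factor $2^k$ in the probability of absorbing an edge. We require in addition
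that the part of the edge outside $U$ has colour $c$ in \emph{one} of the two colourings. The
exchange is still an involution. Moreover, tracing each absorbed edge back to the first edge that
touched it gives an induced path, whose consecutive intersections are monochromatic in a single
colouring.

We count these paths according to their overlaps, in place of the usual $2$-trees or
$\{2,3\}$-trees. Overlap-sensitive counts of this kind were used for hypergraph independent sets by
Hermon, Sly and Zhang \cite{HSZ19}, and for linear hypergraphs in \cite{FGW22}. Odd $k$ needs one
more ingredient. A set of more than $k/2$ vertices from which many paths continue is much less
likely to be monochromatic than the local lemma alone indicates (Lemma~\ref{lem:upper}). Finally, as
in \cite{Moi19,GLLZ19,WY24}, a linear program turns the analysis into an algorithm. Its variables
here are local marginals, in the style of Sherali and Adams \cite{SA90}.

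Section~\ref{sec:prelim} collects the consequences of the local lemma that we need.
Section~\ref{sec:coupling} describes the exchange, and Section~\ref{sec:marginal} the linear
program. Counting and sampling follow in Sections~\ref{sec:count} and~\ref{sec:sampling}. The path
count, which determines the thresholds, is carried out in Section~\ref{sec:parameters}.
Section~\ref{sec:hard} proves Theorem~\ref{thm:hard}, and Section~\ref{sec:conclusion} lists what
remains open.

\section{Preliminary}\label{sec:prelim}

Let $H=(V,\cE)$ be a $k$-uniform hypergraph of maximum degree at most $\Delta$. Write $\cC$ for its
set of proper $q$-colourings and $\mu$ for the uniform distribution on $\cC$. For a partial
colouring $\sigma$, let $\mu(\sigma)$ be the probability of extending $\sigma$. For $A\subseteq V$,
let $\deg(A)$ be the number of edges containing $A$. Distances and paths refer to the graph in which
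two vertices are adjacent if they share an edge. At most $k\Delta$ vertices are within distance $1$
of a given vertex.

Until Section~\ref{sec:hard} we assume $k,q\ge3$, and we fix one of the following regimes.
\begin{enumerate}
\item[(R1)] $\Delta\le q^{k/2}/60$.
\item[(R2)] $H$ has overlap at most $b\le k/2$, and $\Delta\le q^{k-b}/(30k\,2^{k-2b})$.
\item[(R3)] $k=2m+1$, $q\ge1600k^2$, and $\Delta\le q^{m+1}/(2500k)$.
\end{enumerate}
Each regime is preserved when edges are deleted. Put
\[
  \lambda=\frac1q,\qquad \alpha=1+\frac1{10k}.
\]
Then $\ln\alpha\ge0.096/k$ and $\alpha^{2k}<1.23$. In all three regimes
\begin{equation}\label{eq:sparse}
  k\Delta\lambda^{k-1}\le\frac1{30}.
\end{equation}
For (R1) this holds because $kq^{1-k/2}\le\sqrt3$.

\subsection{Lov\'asz Local Lemma}

In this section $\Pr$ refers to a uniformly random colouring in $[q]^V$. We use the local lemma in
the following standard form \cite{EL75}, \cite[Theorem 2.1]{HSS11}. Suppose that each of a finite
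family of bad events shares variables with at most $D$ others and has probability at most
$x(1-x)^D$, where $0<x<1$. Then each bad event has probability at most $x$ conditioned on avoiding
any collection of the others.

Say that a pair $(e,c)\in\cE\times[q]$ is \emph{violated} if every vertex of $e$ has colour $c$.

\begin{lemma}\label{lem:LLL}
  We have $\cC\neq\varnothing$. If $\cS\subseteq\cE\times[q]$ omits at most $j$ pairs, then
  \[
    \Pr[\text{no pair in $\cS$ is violated}]\le\exp(2.2\lambda^kj)\,\Pr[\cC].
  \]
\end{lemma}
\begin{proof}
  Take $x=2\lambda^k$ and $D=kq\Delta$. By \eqref{eq:sparse}, $(1-x)^D\ge1/2$, so the local lemma
  applies to the violations. Forbidding one more pair multiplies the probability by at least $1-x$.
  Since $x\le2/27$, we have $1-x\ge\exp(-2.2\lambda^k)$.
\end{proof}

In regime (R3) we need to use the restrictions that a partial colouring places on its neighbourhood.

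\begin{definition}\label{def:petal}
  Assume (R3) and let $\sigma\in[q]^W$, where $W\subseteq V$. A pair $(A,c)$ with
  $1\le\abs{A}\le m$ is a \emph{petal} of $\sigma$ if there is an edge $e\supseteq A$ such that
  $e\setminus A\subseteq W$ and $\sigma$ gives all of $e\setminus A$ the colour $c$. Put
  \[
    N(\sigma)=\sum_{\text{petals }(A,c)}\deg(A),\qquad \eta=\frac{\lambda^m}{50k\Delta}.
  \]
  In regimes (R1) and (R2) put $N(\sigma)=\eta=0$. In every regime let
  \[
    \psi(\sigma)=(\alpha\lambda)^{\abs{W}}(1+\eta)^{-N(\sigma)}.
  \]
\end{definition}

\begin{lemma}\label{lem:upper}
  For every $W\subseteq V$ and $\sigma\in[q]^W$ we have $\mu(\sigma)\le\psi(\sigma)$.
\end{lemma}
\begin{proof}
  Apply Lemma~\ref{lem:LLL} to the pairs whose edge is disjoint from $W$. This gives
  $\mu(\sigma)\le\lambda^{\abs W}\exp(2.2\Delta\lambda^{k-1}\abs W)$, which by \eqref{eq:sparse}
  settles (R1) and (R2).

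  Assume (R3). For an edge $g$, let $M(g,c)$ be the number of petals $(A,c)$ with $A\subseteq g$.
  Then $\sum_{g,c}M(g,c)=N(\sigma)$ and $M(g,c)\le4^m$. Let $N'$ be the part of this sum that comes
  from edges disjoint from $W$, so that
  \begin{equation}\label{eq:Nprime}
    N'\ge N(\sigma)-4^mq\Delta\abs W.
  \end{equation}
  For each colour $c$, consider the edges $g$ disjoint from $W$ with $M(g,c)\ge1$. Choose a matching
  $\cM_c$ among them greedily, in decreasing order of $M(g,c)$. An edge meets at most $k\Delta$
  edges, itself included, so
  \begin{equation}\label{eq:matching}
    \sum_c\sum_{g\in\cM_c}M(g,c)\ge\frac{N'}{k\Delta}.
  \end{equation}

  Let $T_c$ be the union of the edges in $\cM_c$, and define two events.
  \begin{itemize}
  \item $F_c$: there is no petal $(A,c)$ such that $A$ lies in an edge of $\cM_c$ and all of $A$ has
    colour $c$.
  \item $D_c$: no pair $(e,c)$ with $e\cap(W\cup T_c)=\varnothing$ is violated.
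  \end{itemize}
  These events do not depend on the colours of $W$, and every proper extension of $\sigma$ satisfies
  all of them. We claim that
  \begin{equation}\label{eq:harris}
    \Pr\Big[\bigcap_c(F_c\cap D_c)\Big]\le\Pr\Big[\bigcap_cD_c\Big]\prod_c\Pr[F_c].
  \end{equation}
  Fix $c$, and let $G$ be any intersection of events $F_{c'}$ and $D_{c'}$ with $c'\ne c$. Let $I$
  be the set of vertices of colour $c$; it contains each vertex independently. Recolouring a vertex
  with $c$ cannot destroy $G$, so $\Pr[G\mid I]$ is nondecreasing in $I$. Condition on
  $I\setminus T_c$, which determines $D_c$. The event $F_c$ is a decreasing function of $I\cap T_c$.
  By Harris's inequality \cite{Har60}, an increasing and a decreasing function of independent bits
  are nonpositively correlated. Hence $\Pr[F_c\cap D_c\cap G]\le\Pr[F_c]\Pr[D_c\cap G]$. Applying
  this to each colour in turn proves \eqref{eq:harris}.

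  For $g\in\cM_c$, the events $I\cap g=A$ are disjoint for different petals $(A,c)$ with
  $A\subseteq g$. Each has probability at least $\lambda^m(1-\lambda)^{k-1}\ge\lambda^m/\ee$, as
  $q\ge k$. Therefore $\Pr[F_c]\le\prod_{g\in\cM_c}\exp(-M(g,c)\lambda^m/\ee)$. The event
  $\bigcap_cD_c$ omits at most $q\Delta\abs W+k\Delta\sum_c\abs{\cM_c}$ pairs. By
  Lemma~\ref{lem:LLL} and \eqref{eq:harris},
  \[
    \mu(\sigma)\le\lambda^{\abs W}\exp(2.2\Delta\lambda^{k-1}\abs W)
    \prod_c\prod_{g\in\cM_c}\exp\Big(2.2k\Delta\lambda^k-\frac{M(g,c)\lambda^m}{\ee}\Big).
  \]
  Since $k\Delta\lambda^k\le\lambda^m/2500$ and $M(g,c)\ge1$, each factor in the double product is
  at most $\exp(-M(g,c)\lambda^m/3)$. By \eqref{eq:matching} the double product is at most
  $\exp(-\eta N')$. Now use \eqref{eq:Nprime} together with
  \[
    2.2\Delta\lambda^{k-1}+\eta\,4^mq\Delta\le\frac{0.001}k+\frac{4(4\lambda)^{m-1}}{50k}
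    \le\ln\alpha.
  \]
  We get $\mu(\sigma)\le(\alpha\lambda)^{\abs W}\ee^{-\eta N(\sigma)}\le\psi(\sigma)$.
\end{proof}

\section{The coupling}\label{sec:coupling}

Fix a set $S$ of $k$ vertices; it will be the next edge to be inserted. Let $X$ and $Y$ be two
colourings and let $c$ be a colour. A set $A$ of vertices is
\begin{itemize}
\item \emph{$c$-covered} if $c\in\{X(v),Y(v)\}$ for every $v\in A$;
\item \emph{$c$-pure} if $X(v)=c$ for every $v\in A$, or $Y(v)=c$ for every $v\in A$.
\end{itemize}
An edge $e$ is \emph{active for $U\subseteq V$} if it meets both $U$ and $V\setminus U$ and, for
some colour $c$, the edge $e$ is $c$-covered and $e\setminus U$ is $c$-pure. We fix one such $c$ and
call it the colour of $e$. Algorithm~\ref{alg:explore} absorbs active edges in parallel rounds.

\begin{algorithm}[htbp]
  \caption{The exploration}\label{alg:explore}
  \begin{algorithmic}[1]
    \State \textbf{Input:} \emph{the set $S$, a cutoff $L\ge k$, and access to colourings $X,Y$.}
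    \State $U_0\gets S$
    \For{$r=0,1,2,\dots$}
    \State Let $R_r$ be the union of $U_r$ and all edges that meet $U_r$; read $X$ and $Y$ on $R_r$
    \State Let $\cA_r$ be the set of edges that are active for $U_r$
    \If{$\cA_r=\varnothing$} \textbf{halt} with $U=U_r$ \EndIf
    \State $U_{r+1}\gets U_r\cup\bigcup_{e\in\cA_r}e$
    \If{$\abs{U_{r+1}}>L$} stop and report \textbf{overflow} \EndIf
    \EndFor
  \end{algorithmic}
\end{algorithm}

Write $R$ for the last set that is read and $\cA$ for the union of the sets $\cA_r$. Then
$\abs R\le k\Delta L$, and every edge of $\cA$ lies in $R$. The colouring $Y$ need only be defined
on $R$. We call a colouring of $R$ proper if no edge contained in $R$ is monochromatic. If the
exploration halts, let $(X',Y')$ be obtained from $(X,Y)$ by exchanging $X(v)$ and $Y(v)$ for all
$v\in U$.

\begin{lemma}\label{lem:swap}
  Suppose that the exploration halts on $(X,Y)$. Then on $(X',Y')$ it produces the same sets $U_r$
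  and halts in the same round. If $X$ and $Y$ are proper, then so are $X'$ and $Y'$.
\end{lemma}
\begin{proof}
  We show that, for every round $r$, the same edges are active for $U_r$ in both pairs. If
  $e\subseteq U$, then $X$ and $Y$ are exchanged on all of $e$, and this does not affect activity.

  Let $e\not\subseteq U$. Then $e$ is not active for $U_r$ in $(X,Y)$, as otherwise it would have
  been absorbed. Suppose that it is active for $U_r$ in $(X',Y')$, with colour $c$. Being
  $c$-covered is unaffected by the exchange. The nonempty set
  $e\setminus U\subseteq e\setminus U_r$ is $c$-pure, and it is untouched by the exchange. So $e$ is
  active for $U$ in $(X,Y)$, which contradicts halting.

  Finally, let $X$ and $Y$ be proper, and suppose that $e$ has colour $c$ throughout in $X'$ or in
  $Y'$. Then $e$ meets both $U$ and $V\setminus U$. It is $c$-covered, and $e\setminus U$ is
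  $c$-pure. Again $e$ is active for $U$, a contradiction.
\end{proof}

The next definition describes the witnesses for a large exploration.

\begin{definition}\label{def:chain}
  A \emph{chain} of length $\ell$ is a sequence $P=((e_1,c_1),\dots,(e_\ell,c_\ell))$ of distinct
  edges with colours that has the following two properties. Here $A_i=e_i\cap e_{i+1}$ for
  $1\le i<\ell$.
  \begin{enumerate}
  \item The edges $e_i$ and $e_j$ intersect if and only if $\abs{i-j}\le1$.
  \item If $1<j<i<\ell$ and $c_j=c_i$, then $A_{j-1}\cup A_i$ is not an edge.
  \end{enumerate}
  Let $V(P)=\bigcup_ie_i$. The chain is \emph{open} for $(X,Y)$ if every $e_i$ is $c_i$-covered and
  every $A_i$ is $c_i$-pure.
\end{definition}

A consecutive segment of an open chain is an open chain. Property (2) will be needed only in regime
(R3).

\begin{lemma}\label{lem:chain}
  Every $g\in\cA$ is the last edge of an open chain whose edges belong to $\cA$ and whose first edge
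  meets $S$.
\end{lemma}
\begin{proof}
  Each edge of $\cA$ is active in exactly one round. Suppose that $e\in\cA$ is disjoint from $S$,
  and let $r$ be least such that $e$ meets $U_{r+1}$. Choose an edge of $\cA_r$ that meets $e$, and
  call it the parent of $e$. The edge $e$ itself is active in a round later than $r$.

  Following parents from $g$, we obtain edges $e_1,\dots,e_\ell=g$ with $e_1\cap S\ne\varnothing$.
  They are active in rounds $r_1<\dots<r_\ell$, with colours $c_1,\dots,c_\ell$, and
  \begin{equation}\label{eq:rounds}
    e_i\subseteq U_{r_i+1},\qquad e_{i+1}\cap U_{r_i}=\varnothing.
  \end{equation}
  If $j<i$, then $e_j\subseteq U_{r_i}$, so $e_j$ is disjoint from $e_{i+1}$. This is property (1).
  Each $e_i$ is $c_i$-covered, and $A_i\subseteq e_i\setminus U_{r_i}$ is $c_i$-pure.

  For property (2), suppose that $f=A_{j-1}\cup A_i$ is an edge, where $1<j<i<\ell$ and $c_j=c_i$.
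  Then $f$ is $c_i$-covered, because $A_{j-1}\subseteq e_j$. By \eqref{eq:rounds}, $A_{j-1}$ is
  contained in $U_{r_{i-1}}$, while $A_i$ is disjoint from $U_{r_i}$. Since $A_i$ is $c_i$-pure, $f$
  is active in round $r_{i-1}$. Hence $A_i\subseteq U_{r_{i-1}+1}\subseteq U_{r_i}$, a
  contradiction.
\end{proof}

\section{Computing the marginals}\label{sec:marginal}

Lemma~\ref{lem:swap} is a local statement, and so are the upper bounds of Lemma~\ref{lem:upper}. We
may therefore replace one of the two colourings by any system of local distributions that has these
local properties.

\subsection{The linear program}

Let $\cR$ be the family of sets $T$ such that $S\subseteq T\subseteq V$, $\abs T\le2k\Delta L$, and
every vertex of $T$ is joined to $S$ by a path inside $T$. All sets $R_r$ belong to $\cR$. A search
from $S$ identifies a set $T\in\cR$ by at most $k\Delta\abs T$ yes/no answers. So $\cR$ has
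$\exp(O(L))$ members, and it can be listed in time $\exp(O(L))\poly(n)$. We introduce a variable
$\nu_T(\sigma)\ge0$ for each $T\in\cR$ and $\sigma\in[q]^T$.

\medskip\noindent\textbf{Constraints 1.}
Each $\nu_T$ is a probability distribution. If $T\subseteq T'$, then $\nu_T$ is the marginal of
$\nu_{T'}$.

\medskip\noindent\textbf{Constraints 2.}
If $\sigma$ is not proper, then $\nu_T(\sigma)=0$. If $\sigma$ and $\sigma'$ are proper and differ
only at vertices all of whose edges lie in $T$, then $\nu_T(\sigma)=\nu_T(\sigma')$.

\medskip\noindent\textbf{Constraints 3.}
For every $W\subseteq T$ and $\tau\in[q]^W$, we have
$\sum_{\sigma:\,\sigma|_W=\tau}\nu_T(\sigma)\le\psi(\tau)$.

\medskip
The marginals of $\mu$ form a solution. Indeed, the two colourings in Constraints~2 have the same
proper extensions, and Constraints~3 hold by Lemma~\ref{lem:upper}. The program has rational
coefficients and size $\exp(O(L))$. Hence a solution $\nu$ can be found deterministically in time
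$\exp(O(L))\poly(n)$.

Given a solution $\nu$ and a colouring $X\in\cC$, we run Algorithm~\ref{alg:explore} and generate
$Y$ on demand. First $Y$ is drawn on $S$ from $\nu_S$. In round $r$ it is extended to $R_r$
according to $\nu_{R_r}$, conditioned on the colours drawn so far. When $X\sim\mu$, we call this the
\emph{coupled run}. Its outcome is a pair $(X,Y)=(\xi,\tau)$ with $\xi\in\cC$ and $\tau\in[q]^R$. By
Constraints~1, this outcome has probability $\mu(\xi)\nu_R(\tau)$.

\subsection{Analysis of the LP}

\begin{theorem}\label{thm:marginal}
  There is a constant $K_*=K_*(k,q,\Delta)$ such that, for every solution $\nu$, the coupled run has
  the following properties.
  \begin{enumerate}
  \item For every $z\in\cC$, $\Pr[\text{halt and }X'=z]=\Pr[\text{halt and }X=z]$.
  \item $\Pr[\text{overflow}]\le7\exp(-L/K_*)$.
  \end{enumerate}
  In particular, $\nu_S$ is within total variation distance $7\exp(-L/K_*)$ of the marginal of $\mu$
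  on $S$.
\end{theorem}

We first check that $\psi$ controls the coupled run, although $R$ is chosen adaptively.

\begin{lemma}\label{lem:local}
  For $W\subseteq V$ and $\sigma,\tau\in[q]^W$, the coupled run satisfies
  \[
    \Pr\big[W\subseteq R,\ X|_W=\sigma,\ Y|_W=\tau\big]\le\psi(\sigma)\psi(\tau).
  \]
\end{lemma}
\begin{proof}
  We may assume that $W\subseteq R$ for some outcome. Then we can fix $T\in\cR$ with $W\subseteq T$
  and $\abs T\le k\Delta L$. Modify the run so that $Y$ is first drawn on $T$, and is extended in
  round $r$ to the set $R_r\cup T\in\cR$. By Constraints~1 this does not change the law of the
  outcome. In the modified run $Y|_T$ has law $\nu_T$ and is independent of $X$. The bound now
  follows from Constraints~3 and Lemma~\ref{lem:upper}.
\end{proof}

Accordingly, we define the \emph{weight} of a chain $P$ by
\[
  w(P)=\sum_{\substack{\sigma,\tau\in[q]^{V(P)}\\ P\text{ is open for }(\sigma,\tau)}}
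  \psi(\sigma)\psi(\tau).
\]
The following estimate is proved in Section~\ref{sec:parameters}.

\begin{lemma}\label{lem:weight}
  There is a constant $K_0=K_0(k,q,\Delta)\ge1$ such that, for every edge $e$ and every $\ell\ge1$,
  the chains of length $\ell$ with first edge $e$ have total weight at most $K_0(5/6)^\ell$.
\end{lemma}

Lemma~\ref{lem:weight} limits the depth of the exploration. To limit its size, we bound all moments
of $\abs{\cA}$, in the spirit of the tree-graph inequalities of Aizenman and Newman \cite{AN84}.

\begin{lemma}\label{lem:moments}
  Let $K_1=130k^4\Delta^4K_0$. In the coupled run, $\E\abs{\cA}^t\le2\,t!\,K_1^t$ for every integer
  $t\ge0$.
\end{lemma}
\begin{proof}
  Call a sequence $(P_1,\dots,P_t)$ \emph{admissible} if each $P_i$ is of one of the two kinds
  below. The sets $T_i$ are defined along the way, starting from $T_0=S$.
  \begin{itemize}
  \item $P_i$ is an edge at distance at most $2$ from $T_{i-1}$. We give it length $0$ and weight
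    $1$, and we put $T_i=T_{i-1}$.
  \item $P_i$ is a chain such that $V(P_i)$ has distance at least $3$ from $T_{i-1}$, and its first
    edge has distance exactly $3$ from $T_{i-1}$. We put $T_i=T_{i-1}\cup V(P_i)$.
  \end{itemize}

  Every tuple $(g_1,\dots,g_t)\in\cA^t$ yields an admissible sequence as follows. If $g_i$ is within
  distance $2$ of $T_{i-1}$, let $P_i=g_i$. Otherwise take the chain of Lemma~\ref{lem:chain} that
  ends in $g_i$. Let $P_i$ be the segment after the last edge within distance $2$ of $T_{i-1}$; such
  an edge exists because the first edge meets $S$. The sequence determines the tuple. Hence
  $\abs{\cA}^t$ is at most the number of admissible sequences whose chains lie in $R$ and are open.

  Fix an admissible sequence, and let $W$ be the union of the vertex sets of its chains. Let
  $\sigma\in[q]^W$. A petal of $\sigma|_{V(P_i)}$ is a petal of $\sigma$, and all its vertices are
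  within distance $1$ of $V(P_i)$. Different chains are at distance at least $3$, so they have no
  petal in common. Thus $\psi(\sigma)\le\prod_i\psi(\sigma|_{V(P_i)})$, where the product is over
  the chains. By Lemma~\ref{lem:local}, the probability that all the chains lie in $R$ and are open
  is at most $\prod_iw(P_i)$.

  Now fix the lengths $\ell_1,\dots,\ell_t\ge0$ and let $\ell$ be their sum. Then
  $\abs{T_{i-1}}\le k(1+\ell)$, so at most $k^4\Delta^4(1+\ell)$ edges are within distance $3$ of
  $T_{i-1}$. Sum over $P_t,\dots,P_1$ in this order, using Lemma~\ref{lem:weight}. This gives
  \[
    \E\abs{\cA}^t\le(k^4\Delta^4K_0)^t\sum_{\ell_1,\dots,\ell_t\ge0}(1+\ell)^t(5/6)^\ell.
  \]
  To finish, use $(1+\ell)^t\le t!\,10^t\ee^{(1+\ell)/10}$ and
  $\sum_{j\ge0}(\frac56\ee^{1/10})^j<13$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:marginal}]
  By Lemma~\ref{lem:swap}, the map $(X,Y)\mapsto(X',Y')$ is an involution on the halting outcomes
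  that consist of two proper colourings, and it preserves $U$ and $R$. The colourings $Y$ and $Y'$
  differ only on $U$, and every edge that meets $U$ lies in $R$. So $\nu_R(Y)=\nu_R(Y')$ by
  Constraints~2. Also $\mu(X)=\mu(X')$. The involution therefore preserves probabilities, which
  proves (1).

  Lemma~\ref{lem:moments} gives $\E\exp(\abs{\cA}/(2K_1))\le4$. An overflow implies
  $k+k\abs{\cA}>L$. Markov's inequality now gives (2) with $K_*=2kK_1$.

  The last assertion follows from (1) and (2), because $X'|_S=Y|_S$ whenever the run halts.
\end{proof}

\section{Approximate counting}\label{sec:count}

Order the edges of $H$ as $S_1,\dots,S_M$, where we may assume $M\ge1$. Let $H_i$ be the hypergraph
on $V$ with edges $S_1,\dots,S_i$. Write $\cC_i$ for its set of proper colourings and $\mu_i$ for
the uniform distribution on $\cC_i$. Given $0<\eps<1$, put
\[
  \zeta=\frac{\eps}{8M},\qquad L=\max\{k,\lceil K_*\ln(7/\zeta)\rceil\}.
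\]
For each $i$ we solve the linear program for $H_{i-1}$ with $S=S_i$, and we call the solution
$\nu^i$. The total time is $\poly(n,1/\eps)$. Let $p_i=\abs{\cC_i}/\abs{\cC_{i-1}}$, and let
$\widehat p_i$ be the probability under $\nu^i_{S_i}$ that $S_i$ is not monochromatic. By
Theorem~\ref{thm:marginal} and Lemma~\ref{lem:upper},
\begin{equation}\label{eq:ratio}
  \abs{\widehat p_i-p_i}\le\zeta,\qquad p_i\ge1-q(\alpha\lambda)^k\ge\frac78.
\end{equation}

\begin{theorem}\label{thm:FPTAS}
  In each of the regimes (R1)--(R3) there is an FPTAS for $\abs{\cC}$.
\end{theorem}
\begin{proof}
  We have $\abs{\cC}=q^n\prod_ip_i$. By \eqref{eq:ratio}, $\abs{\ln(\widehat p_i/p_i)}\le2\zeta$.
  Hence $q^n\prod_i\widehat p_i$ is within a factor $\ee^{\eps}$ of $\abs{\cC}$.
\end{proof}

\section{Sampling}\label{sec:sampling}

The same linear programs let us update a sample whenever an edge is inserted. This scheme of
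successive updates is the one used in \cite{WY24}.

\begin{algorithm}[htbp]
  \caption{The sampler}\label{alg:sample}
  \begin{algorithmic}[1]
    \State Draw $X$ uniformly from $[q]^V$
    \For{$i=1,\dots,M$}
    \State Draw $Y$ on $S_i$ from $\nu^i_{S_i}$, conditioned on $S_i$ not being monochromatic
    \State Run Algorithm~\ref{alg:explore} in $H_{i-1}$ with $S=S_i$, extending $Y$ on demand from
    $\nu^i$
    \If{it overflows} \Return failure \EndIf
    \State $X\gets X'$
    \EndFor
    \State \Return $X$
  \end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:sampling}
  In each of the regimes (R1)--(R3), Algorithm~\ref{alg:sample} runs in time $\poly(n,1/\eps)$, and
  its output is within total variation distance $\eps$ of $\mu$.
\end{theorem}
\begin{proof}
  Suppose that $X\sim\mu_{i-1}$ at the start of iteration $i$. For $z\in\cC_i$, let $u(z)$ be the
  probability that the unconditioned coupled run halts with $X'=z$. By Theorem~\ref{thm:marginal},
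  $u(z)\le\mu_{i-1}(z)=p_i\mu_i(z)$ and $\sum_{z\in\cC_i}u(z)\ge p_i-\zeta$.

  If $X'\in\cC_i$, then $Y$ is not monochromatic on $S_i$. So iteration $i$ produces $z$ with
  probability $u(z)/\widehat p_i$. Both this probability and $\mu_i(z)$ are at least
  $u(z)/(p_i+\zeta)$. Hence the result of the iteration is within total variation distance
  $1-(p_i-\zeta)/(p_i+\zeta)\le3\zeta$ of $\mu_i$.

  An iteration applies a fixed Markov kernel to $X$, so it does not increase earlier errors. The
  total error is at most $3\zeta M<\eps/2$. The remaining slack covers the simulation of rational
  probabilities by fair coins. Each iteration takes polynomial time.
\end{proof}

\section{Settling the parameters}\label{sec:parameters}

It remains to prove Lemma~\ref{lem:weight}. In this section $X$ and $Y$ are independent uniformly
random colourings, not necessarily proper. For a chain $P$ of length $\ell$, the definition of the
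weight gives
\begin{equation}\label{eq:weight}
  w(P)\le1.23^\ell\;\E\Big[\mathbf 1[P\text{ is open}]\,
  (1+\eta)^{-N(X|_{V(P)})-N(Y|_{V(P)})}\Big].
\end{equation}
Let $A_0=\varnothing$. For $i<\ell$ put $a_i=\abs{A_i}$ and $p_i=k-a_{i-1}-a_i$. Thus $p_i$ is the
number of vertices of $e_i$ that lie in no other edge of the chain.

We expose $X$ and $Y$ on $e_1,e_2,\dots$ in turn. A vertex is $c$-covered with probability
$\gamma=2\lambda-\lambda^2$. Given $c_i$ and the earlier exposures, the vertices of
$e_i\setminus A_{i-1}$ satisfy the conditions for openness with probability at most
\begin{equation}\label{eq:step}
  2\lambda^{a_i}\gamma^{p_i}.
\end{equation}
Once they are exposed, there are at most two choices for $c_{i+1}$, because $A_i$ is nonempty and
must be $c_{i+1}$-covered.

\subsection{Regimes (R1) and (R2)}

Put $x=\gamma\sqrt q=2\lambda^{1/2}-\lambda^{3/2}$. Since $q\ge3$, we have
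$x\le5/\sqrt{27}<0.9623$.

Fix the edges $e_1,\dots,e_\ell$. By \eqref{eq:step}, the expected number of colour sequences that
make the chain open is at most
\[
  q\prod_{i<\ell}4\lambda^{a_i}\gamma^{p_i}\le q\prod_{i<\ell}4\lambda^{k/2}x^{p_i}.
\]
Here we used $\sum_{i<\ell}a_i\ge\sum_{i<\ell}(a_{i-1}+a_i)/2=\sum_{i<\ell}(k-p_i)/2$.

Let $\Lambda$ be the maximum of $(1+p)x^p$ over the possible values $p$ of the numbers $p_i$. Fix
$e_1,\dots,e_i$, and let $B=e_i\setminus A_{i-1}$. For any choice of $e_{i+1}$ we have
$a_i=\abs{e_{i+1}\cap B}\ge1$ and $\abs B=a_i+p_i\le(1+p_i)a_i$. Therefore
\[
  \sum_{e_{i+1}}x^{p_i}\le\Lambda\sum_{e_{i+1}}\frac{\abs{e_{i+1}\cap B}}{\abs B}\le\Lambda\Delta.
\]
Sum over $e_\ell,\dots,e_2$ in this order. By \eqref{eq:weight}, the total weight is at most
$1.23^\ell q\,(4\Lambda\Delta\lambda^{k/2})^{\ell-1}$.

In regime (R1), $\Lambda\le1/(\ee x\ln(1/x))$ evaluated at $x=0.9623$, which is less than $10$. So
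$4\Lambda\Delta\lambda^{k/2}\le2/3$. In regime (R2), we have $k-2b\le p_i\le k-1$. Hence
$\Lambda\le k(2\sqrt\lambda)^{k-2b}$ and $4\Lambda\Delta\lambda^{k/2}\le4/30$. As
$1.23\cdot\frac23<\frac56$, Lemma~\ref{lem:weight} follows in both regimes.

\subsection{Regime (R3)}

The case $\ell=1$ is trivial, so let $\ell\ge2$. Call an index $i$ with $1<i<\ell$ \emph{tight} if
$a_{i-1}>m$ and $p_i=0$. A direct count would lose a factor $q$ at each tight index. We recover it
from the petals.

For $1<i<\ell$ with $a_{i-1}>m$, let $\cF_i$ be the family of sets $A$ disjoint from $A_{i-1}$ such
that
\[
  A_{i-1}\cup A\in\cE,\qquad\text{and}\qquad
  A_{j-1}\cup A\notin\cE\ \text{ for every tight $j<i$ with $c_j=c_i$}.
\]
Put $y_i=\sum_{A\in\cF_i}\deg(A)$. The family $\cF_i$ is determined by the edges
$e_1,\dots,e_{i-1}$, the sets $A_1,\dots,A_{i-1}$ and the colours $c_1,\dots,c_i$. If $i$ is tight,
then $A_i\in\cF_i$ by property (2) of Definition~\ref{def:chain}.

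Suppose that the chain is open. The set $A_{i-1}$ is $c_{i-1}$-pure and $c_i$-covered. If
$c_i\ne c_{i-1}$, then the other colouring must give all of $A_{i-1}$ the colour $c_i$. So $A_{i-1}$
is $c_i$-pure in either case. It follows that $(A,c_i)$ is a petal of $X|_{V(P)}$ or of $Y|_{V(P)}$
for every $A\in\cF_i$. By the definition of $\cF_i$, different tight indices give different petals.
Consequently
\begin{equation}\label{eq:petals}
  (1+\eta)^{-N(X|_{V(P)})-N(Y|_{V(P)})}\le\prod_{1<i<\ell}f_i,\qquad\text{where }
  f_i=\begin{cases}(1+\eta)^{-y_i}&\text{if $i$ is tight},\\1&\text{otherwise}.\end{cases}
\end{equation}

We now build the chain in steps.
\begin{itemize}
\item Step $1$ chooses $c_1$ and $A_1\subset e_1$, and exposes $e_1$.
\item For $1<i<\ell$, step $i$ chooses $c_i$, an edge $e_i\supseteq A_{i-1}$ and a nonempty set
  $A_i\subseteq e_i\setminus A_{i-1}$. It then exposes $e_i\setminus A_{i-1}$.
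\item Step $\ell$ chooses $c_\ell$ and $e_\ell\supseteq A_{\ell-1}$.
\end{itemize}
We only allow choices that can be completed to a chain. Let $K=400k$, so that $2k/K=1/200$ and
$2kK\lambda\le1/2$. Define the potential
\[
  h(A)=\begin{cases}K^{\abs A-m}&\text{if }\abs A>m,\\
    (K\lambda)^{m-\abs A}\deg(A)/\Delta&\text{if }\abs A\le m.\end{cases}
\]
We claim that for $1<i<\ell$, any outcome of the earlier steps and any $c_i$,
\begin{equation}\label{eq:contract}
  \sum_{e_i,A_i}2^{p_i}\lambda^{k-a_{i-1}}f_i\,h(A_i)\le\frac{h(A_{i-1})}6.
\end{equation}
To prove this, note that for a given $e_i$ there are at most $k^p$ sets $A_i$ with $p_i=p$.

\medskip\noindent\emph{Case 1: $a_{i-1}=m-s$ with $s\ge0$.}
Then $a_i=m+1+s-p_i$. So $h(A_i)\le K^{1+s-p_i}$ if $p_i\le s+1$, and
$h(A_i)\le(K\lambda)^{p_i-s-1}$ otherwise. There are at most $\deg(A_{i-1})$ choices for $e_i$. The
left-hand side of \eqref{eq:contract} is therefore at most
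\begin{align*}
  &\deg(A_{i-1})\,\lambda^{m+1+s}\Big(K^{1+s}\sum_{p\ge0}(2k/K)^p
    +(2k)^{1+s}\sum_{j\ge1}(2kK\lambda)^j\Big)\\
  &\qquad\le1.02\deg(A_{i-1})\,\lambda^{m+1+s}K^{1+s}
    =1.02K\Delta\lambda^{m+1}h(A_{i-1}).
\end{align*}
This is at most $h(A_{i-1})/6$, because $K\Delta\lambda^{m+1}\le0.16$.

\medskip\noindent\emph{Case 2: $a_{i-1}=m+d$ with $d\ge1$.}
Then $h(A_{i-1})=K^d$ and $a_i=m-(d-1+p_i)\le m$. The terms with $p_i\ge1$ contribute at most
\[
  \Delta\lambda^{m+1-d}\sum_{p\ge1}(2k)^p(K\lambda)^{d-1+p}
  \le4k\Delta\lambda^{m+1}K^d\le\frac{K^d}{625}.
\]
If $p_i=0$, then $i$ is tight, $A_i\in\cF_i$, and $A_i$ determines $e_i$. Since
$(1+\eta)^{y_i}\ge\eta y_i$, these terms contribute at most
\[
  \lambda^{m+1-d}(K\lambda)^{d-1}\,\frac{y_i}{\Delta}\,(1+\eta)^{-y_i}
  \le\frac{K^{d-1}\lambda^m}{\eta\Delta}=50kK^{d-1}=\frac{K^d}8.
\]
As $\frac1{625}+\frac18<\frac16$, this proves \eqref{eq:contract}.

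\medskip
We can now sum over the steps in reverse order. Step $\ell$ has at most
$2\deg(A_{\ell-1})\le2\Delta q^m\,h(A_{\ell-1})$ choices. For $1<i<\ell$ there are at most two
choices of $c_i$, and the probability \eqref{eq:step} is at most
$2\cdot2^{p_i}\lambda^{k-a_{i-1}}$. By \eqref{eq:contract}, step $i$ replaces $h(A_i)$ by at most
$\frac23h(A_{i-1})$. Step $1$ has at most $q2^k$ choices, and $h(A_1)\le K^m$. By \eqref{eq:weight}
and \eqref{eq:petals}, the total weight is at most
\[
  1.23^\ell\cdot q2^kK^m\cdot(2/3)^{\ell-2}\cdot2\Delta q^m.
\]
This completes the proof of Lemma~\ref{lem:weight}. \qed

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:overlap}]
  Theorems~\ref{thm:FPTAS} and~\ref{thm:sampling} cover the regimes (R1)--(R3). Suppose that $k$ is
  odd, $\Delta\le q^{(k+1)/2}/(2500k)$ and $q<1600k^2$. Then $\Delta\le40q^{k/2}/2500$, so (R1)
  holds.

  The simplified conditions follow from three inequalities: $87^{k/2}\ge60$,
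  $87^{(k+1)/2}\ge2500k$, and $14^{k-1}\ge30k\,2^{k-2}$. All three hold for every $k\ge3$.
\end{proof}

\section{Hardness}\label{sec:hard}

Our reduction replaces vertices by blocks, as in \cite{BGGGS19,GGW23}. It pads edges with private
vertices, as suggested in \cite{GGW23}; see also \cite{QW22}. Because we allow a large constant $C$,
a blow-up argument in the style of Luby and Vigoda \cite{LV99} can replace the analysis of phases in
\cite{GGW23}. We use three known facts.
\begin{enumerate}
\item[(F1)] For some absolute constant $0<\delta<1$, it is NP-hard to approximate the independence
  number of graphs of maximum degree $3$ within a factor $1+\delta$ \cite{AK00}.
\item[(F2)] For $q\ge3$, deciding $q$-colourability of graphs of maximum degree at most $2q$ is
  NP-hard \cite{EHK98}.
\item[(F3)] For $q\ge2$ and $k\ge3$, $q$-colourability of $k$-uniform hypergraphs of maximum degree
  at most $\Delta$ is NP-hard if $\Delta\ge2kq^k\ln q+2q$ \cite[Section 2]{GGW23}.
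\end{enumerate}

\begin{lemma}\label{lem:hard}
  There is an absolute constant $J$ with the following property. Let $2\le b\le k/2$ and
  $q^{b-1}\ge1+5/\delta$. Then it is NP-hard to approximate, within a factor $2$, the number of
  proper $q$-colourings of $k$-uniform hypergraphs with overlap at most $b$ and maximum degree at
  most $3Jq^{k-b}$.
\end{lemma}
\begin{proof}
  Choose $0<\beta<1$ with $\beta\ln(\ee/\beta)\le\delta/40$, and an integer
  $J\ge\max\{\beta^{-2},40/\delta\}$. Put
  \[
    r=Jq^{k-b},\qquad \theta=q^{2b-k},\qquad \varphi=\frac1{q^b-q},\qquad t=r\varphi.
  \]
  Then $t\ge\theta t\ge J$ and $q\varphi\le\delta/5$.

  Let $G$ be a graph on $n$ vertices with maximum degree at most $3$. Its independence number
  $\iota$ is at least $n/4$. Replace each vertex of $G$ by $r$ disjoint blocks of $b$ vertices. For
  each edge $uv$ of $G$, each block of $u$ and each block of $v$, add a hyperedge made of these two
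  blocks and $k-2b$ new private vertices. The resulting hypergraph has overlap at most $b$ and
  maximum degree at most $3r$.

  Give a block the state $c$ if all its vertices have colour $c$, and the state $0$ if it is not
  monochromatic. Let $j_{v,c}$ be the number of blocks of $v$ in state $c\in[q]$. If both blocks of
  a hyperedge are in the same nonzero state, then a fraction $\theta$ of the colourings of its
  private vertices is excluded. Otherwise none is. So the number of proper colourings is
  $q^{n'}(q^b-q)^{rn}Z$, where $n'$ is the number of private vertices and, with $0^0=1$,
  \[
    Z=\sum_{\text{states}}\ \prod_{c\in[q]}\Big(\prod_v\varphi^{j_{v,c}}
    \prod_{uv\in E(G)}(1-\theta)^{j_{u,c}j_{v,c}}\Big).
  \]

  For a lower bound, allow nonzero states only on a maximum independent set. This gives
  $Z\ge(1+q\varphi)^{r\iota}$, and hence $\ln Z\ge(1-\delta/5)\,qt\iota$.

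  For an upper bound, note that at most $\prod_{v,c}r^{j_{v,c}}/j_{v,c}!$ assignments of states have
  given counts. Hence $Z\le Z_1^q$, where
  \[
    Z_1=\sum_{j\in\mathbb Z_{\ge0}^{V(G)}}\ \prod_v\frac{t^{j_v}}{j_v!}
    \prod_{uv\in E(G)}\ee^{-\theta j_uj_v}.
  \]
  Split this sum according to the set $T=\{v:j_v\ge\beta t\}$. The set $T$ spans at least
  $\abs T-\iota$ edges of $G$, and each of them contributes a factor of at most
  $\exp(-\theta\beta^2t^2)\le\ee^{-t}$. Summing over $j_v$ gives at most $\ee^t$ if $v\in T$. If
  $v\notin T$, it gives at most
  \[
    \sum_{j<\beta t}\frac{t^j}{j!}\le\beta^{-\beta t}\sum_{j\ge0}\frac{(\beta t)^j}{j!}
    =(\ee/\beta)^{\beta t}.
  \]
  Therefore $Z_1\le2^n\ee^{t\iota}(\ee/\beta)^{\beta tn}$, and so
  $\ln Z\le qt(\iota+\delta n/20)\le(1+\delta/5)\,qt\iota$.

  An error of a factor $2$ in $Z$ changes $(\ln Z)/(qt)$ by at most $1/(2J)\le\delta\iota/80$. A
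  factor $2$ approximation to $Z$ thus determines $\iota$ within a factor $1+\delta$, and (F1)
  applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
  Lemma~\ref{lem:hard} gives the statement on bounded overlap. With $b=\lfloor k/2\rfloor$, it also
  gives the first statement for all but finitely many pairs $(q,k)$ with $k\ge4$.

  For $k=3$ and $q\ge3$ we use a gadget similar to one in \cite{BDK08}. The complete $3$-uniform
  hypergraph on $2q$ vertices is $q$-colourable, and each of its proper colourings uses every colour
  exactly twice. Take a graph of maximum degree at most $2q$. For each of its edges $uv$, add a new
  copy of the gadget, together with the hyperedges $\{u,v,w\}$ for all $w$ in that copy. The
  resulting hypergraph has maximum degree at most $4q^2$, and it is $q$-colourable if and only if
  the graph is. An FPRAS distinguishes zero from a positive number, so (F2) applies.

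  Only finitely many pairs $(q,k)$ remain. They are covered by (F3) after increasing $C$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

The results above determine the optimal exponent of $\Delta$ for every $k\ge3$. The strongest
statement one could hope for is an algorithm for all $\Delta\le cq^{\lceil k/2\rceil}$, with $c$ an
absolute constant. We have proved this for even $k$ and $q\ge3$, and we fall short of it in two
cases. For odd $k$ we lose a factor $O(\min\{k,\sqrt q\})$. Factors of $k$ enter through the
matchings in Lemma~\ref{lem:upper} and through the choice of $A_i$ in \eqref{eq:contract}. For $q=2$
the quantity $x$ of Section~\ref{sec:parameters} exceeds $1$, and our path count diverges. In that
case \eqref{eq:previous} is within a factor $O(k)$ of Theorem~\ref{thm:hard}.

For linear hypergraphs, Theorem~\ref{thm:overlap} reaches degree $(q/2)^{k-1}/(15k)$, whereas the
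conjecture in \cite{GGW23} is $q^{k-1}$ up to factors polynomial in $k$. The base $2$ appears
because a vertex that lies in only one edge of a chain may take its colour from either $X$ or $Y$.

Finally, the exponents of our running times depend on $k$, $q$ and $\Delta$. In the smaller range
\eqref{eq:previous}, randomized algorithms with an absolute exponent are known \cite{LWYZZ26,JMP26}.
It would be interesting to obtain such algorithms throughout the range of Theorem~\ref{thm:main}.

\end{document}
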